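\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\cA}{\mathscr A}
\newcommand{\cC}{\mathscr C}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cI}{\mathscr I}
\newcommand{\cK}{\mathscr K}
\newcommand{\cL}{\mathscr L}
\newcommand{\cM}{\mathscr M}
\newcommand{\cN}{\mathscr N}
\newcommand{\cO}{\mathscr O}
\newcommand{\cV}{\mathscr V}
\newcommand{\gS}{\mathfrak S}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\D}{\mathbf D^b}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\iso}{\cong}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Arr}{Arr}
\DeclareMathOperator{\HH}{HH}
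\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dv}{div}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Singular Moduli Spaces of Sheaves on K3 Surfaces and Hilbert Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $v$ be a Mukai vector of square $2n-2$ on a projective K3 surface $X$. If $v$ is primitive, the derived category of its moduli space, twisted by the $n$-th power of the obstruction to a universal sheaf, is equivalent to the derived category of the Hilbert scheme $X^{[n]}$. This is due to C\u ald\u araru for $n=1$ and to Zhang for $n\geq2$. We remove the hypothesis that $v$ be primitive, for every $X$ and every $v$ of positive square. The moduli space is then singular, and the role of its twisted derived category is played by the reduced quasi-BPS category of P\u adurariu and Toda. We also prove that these categories have Serre functor $[2n]$ in every weight coprime to $v$.
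\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $X$ be a complex projective K3 surface, $v$ a Mukai vector, and $M$ the moduli space of sheaves of class $v$ that are semistable for a $v$-generic polarization. We assume that $M$ is non-empty, and we write
\[ v=dv_0,\qquad (v.v)=2n-2, \]
with $v_0$ primitive and $d\geq1$. If $d=1$, then $M$ is smooth and projective of dimension $2n$, and there is a class $\alpha\in\Br(M)$ for which $X\times M$ carries an $\alpha^{-1}$-twisted universal sheaf. Building on work of Mukai~\cite{Muk}, C\u ald\u araru computed $\alpha$ when $M$ is a surface, and showed that $M$ and $\alpha$ together determine the derived category of $X$.
\vspace{2mm}

\noindent
{\bf Theorem (C\u ald\u araru~\cite[Theorem 1.2]{Cal}).}
{\em If $v$ is primitive and isotropic, then $\D(M,\alpha)\iso\D(X)$.}

\subsection{}
The assumption that $v$ be isotropic has since been removed. Mattei and Meinsma~\cite{MM} extended the computation of $\alpha$ to all dimensions, and Zhang found the right form of the equivalence.
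\vspace{2mm}

\noindent
{\bf Theorem (Zhang~\cite{Zha}).}
{\em If $v$ is primitive and $n\geq2$, then $\D(M,\alpha^n)\iso\D(X^{[n]})$.}
\vspace{2mm}

Zhang's proof uses Markman's projectively hyperholomorphic bundles and the D-equivalence theorem of~\cite{MSYZ}. It depends on $M$ being a compact hyperk\"ahler manifold.

\subsection{}
This paper is about the remaining assumption, that $v$ be primitive. Suppose that $d>1$ and $(v.v)>0$. Then the moduli space of stable sheaves is not compact, and $M$ is singular. Apart from O'Grady's tenfold, $M$ has no symplectic resolution~\cite{KLS}.

P\u adurariu and Toda~\cite{PT} constructed a substitute for the twisted derived category in this situation. Their {\em reduced quasi-BPS category} $\T(v)_w$ consists of the complexes on the moduli stack on which scalar automorphisms act with weight $w$, and which satisfy a weight bound at the polystable points (see~\ref{subsec:window}). For primitive $v$ the bound is vacuous, and
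\[ \T(v)_{-w}=\D(M,\alpha^w). \]
For $w$ coprime to $d$, they proved that $\T(v)_w$ is smooth and proper, and that its Serre functor is a shift \'etale locally on $M$. They expected the latter to hold globally, and they conjectured that $\T(v)_w$ is deformation equivalent to $\D(X^{[n]})$. Toda~\cite{Tod} discusses whether these categories are twisted derived categories of holomorphic symplectic manifolds, in connection with a Langlands-type conjecture for one-dimensional sheaves.

\subsection{}
From now on we assume that either $(v.v)>0$, with $d$ arbitrary, or $v$ is primitive and isotropic. Let $\dv(v)$ be the greatest common divisor of the products of $v$ with algebraic Mukai vectors. Note that $d$ divides both $\dv(v)$ and $n-1$. Our results are the following.

\begin{theorem}
\label{thm:main1}
For every $X$ and $v$ as above, and every $w\equiv\pm n$ modulo $\dv(v)$, there is an equivalence
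\[ \T(v)_w\iso\D(X^{[n]}). \]
\end{theorem}

\begin{theorem}
\label{thm:main2}
For every $w$ coprime to $d$, the Serre functor of $\T(v)_w$ is isomorphic to the shift $[2n]$.
\end{theorem}

For $d=1$, Theorem~\ref{thm:main1} gives the two theorems quoted above, and our proof uses neither of them. For $d>1$ it gives, in the stated weights, an actual equivalence where~\cite{PT} conjecture a deformation equivalence. There is no generality assumption on $X$, and no assumption on the rank of $v$.

For example, O'Grady's singular tenfold is the case $d=2$, $(v_0.v_0)=2$. Here $n=5$ and $\dv(v)$ divides $4$, so $\T(v)_w\iso\D(X^{[5]})$ for every odd $w$.

\subsection{}
We start from the $n$-th exterior tensor power of the universal sheaf, which defines a functor $U:\T(v)_{-n}\to\D(X^{[n]})$. For $n=1$ this is C\u ald\u araru's equivalence, but in general it is not an equivalence. The dual universal sheaf defines a second functor $D$, with values in $\D(X^{[n-2]})$, and we prove that
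\[ U^*U\iso\id\oplus\, D^*D[2], \]
where a star denotes the left adjoint. This looks like the commutation relation in weight $-1$ of a categorical $\mathfrak{sl}_2$-action. Given a full action, the Rickard complex would provide the equivalence, as in~\cite{CR,CKL}. Geometry gives us only three weight spaces, and the second half of the proof shows that three are enough.

Several of the ideas have precedents. Bati, Luo and Thomas~\cite{BLT} correct the exterior tensor square of a universal object by one cone, to obtain a kernel for the theorem of Kemboi and Segal on the variety of lines of a cubic fourfold. Krug~\cite{Kru} studies embeddings of derived categories of moduli spaces into symmetric powers. Our weight estimate is of the kind familiar from window categories~\cite{SV,PT}. The analysis of simple modules in Section~\ref{sec:correct} is modelled on~\cite{CR}, and the passage from a stable equivalence to an equivalence adapts methods of Okuyama~\cite{Oku} and Linckelmann~\cite{Lin}.

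\subsection{}
Section~\ref{sec:qbps} recalls what we need about quasi-BPS categories. The commutation relation is proved in Section~\ref{sec:sym}. Section~\ref{sec:correct}, which is independent of the geometry, shows how such a relation produces a fully faithful functor. In Section~\ref{sec:proofs} we deduce the two theorems and describe the cases that we do not treat.
\vspace{2mm}

\noindent\textbf{Conventions.}
We work over $\C$. Triangulated categories are idempotent complete and come with dg enhancements, and functors between them are dg functors. Operations on sheaves are derived unless we say otherwise. Functors between smooth and proper categories have both adjoints. They form a triangulated category in which the total spaces $\Hom^*$ are finite-dimensional, so the Krull--Schmidt theorem holds for them.

\section{Quasi-BPS categories}
\label{sec:qbps}

In this section we fix notation and collect known facts. The main reference is~\cite{PT}.

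\subsection{}
\label{subsec:stack}
Let $\cM$ be the moduli stack of semistable sheaves of class $v$, and let $\cF$ be the universal sheaf on $X\times\cM$. The stack $\cM$ is the quotient of an open subset of a Quot scheme by a general linear group. Its good moduli space $M$ is a normal projective variety with $H^1(M,\cO_M)=0$ (\cite{Muk,PR}). Under our assumption on $v$, the stack $\cM$ coincides with the reduced derived moduli stack (\cite{KLS}, \cite[1.2]{PT}). This means that $\cM$ is a local complete intersection, and that the derived moduli stack $\mathfrak M$ is locally obtained from it by imposing one more equation, which is identically zero. The extra equation corresponds to the trace $\Ext^2(F,F)\to\C$.

Let $\cE$ be the perfect complex on $\cM\times\cM$ with fiber $\RHom(F,F')$ at $(F,F')$. It has rank $2-2n$. By Serre duality, exchanging the two factors takes $\cE[2]$ to $\cE^\vee$. Fix a sheaf $F_0$ in $\cM$, and let $\cL$ be the line bundle on $\cM$ with fibers $\det\RHom(F,F_0)$. Then
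\begin{equation}
\label{eq:det}
\det\cE\iso\cL\boxtimes\cL^{-1}.
\end{equation}
Indeed, the stabilizers of closed points act on both sides by the same characters, so the ratio of the two sides descends to $M\times M$. It is trivial on the two slices through $F_0$, and hence trivial, because $H^1(M,\cO_M)=0$.

\subsection{}
\label{subsec:local}
Consider two points of $M$, given by polystable sheaves $\bigoplus V_j\otimes F_j$ and $\bigoplus V'_j\otimes F_j$. The $F_j$ are distinct stable sheaves, and some $V_j$ or $V'_j$ may be zero. Since the polarization is generic, $v(F_j)=d_jv_0$ for some integers $d_j>0$. For collections of vector spaces indexed by $j$ we write
\begin{gather*}
|V|=\sum_j d_j\dim V_j,\qquad \Hom(V,V')=\bigoplus_j\Hom(V_j,V'_j),\\
\Arr(V,V')=\bigoplus_{i,j}\Hom(V_i,V'_j)\otimes\Ext^1(F_i,F_j).
\end{gather*}
The Riemann--Roch theorem gives
\begin{equation}
\label{eq:RR}
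\dim\Arr(V,V')-2\dim\Hom(V,V')=|V|\,|V'|\,(v_0.v_0).
\end{equation}

The dg category formed by the $F_j$ is formal (\cite{BZ,Dav}). Consequently, the formal neighborhood in $\cM$ of the fiber over the first point is that of the nilpotent fiber in $[\mu^{-1}(0)/\GL(V)]$, where $\mu$ is the quadratic moment map on $\Arr(V,V)$. The universal sheaf is the twisted complex defined by the tautological element $\xi\in\Arr(V,V)$. On the product of the two formal neighborhoods, $\cE$ is therefore the complex
\begin{equation}
\label{eq:localE}
\Hom(V,V')\longrightarrow\Arr(V,V')\longrightarrow\Hom(V,V').
\end{equation}
Its first map is $\phi\mapsto\xi'\phi-\phi\xi$. Its second map is, up to sign, the transpose of the map $\psi\mapsto\xi\psi-\psi\xi'$ defined on $\Hom(V',V)$.

\subsection{}
\label{subsec:window}
The category $\T(v)_w\subset\D(\cM)$ is defined by a condition at each point of $M$. Push an object forward to the completion of $\Arr(V,V)$ along the nilpotent fiber, and take its minimal equivariant free resolution. For every cocharacter $\lambda$ of $\GL(V)$, the $\lambda$-weights of the generators must differ from $\frac wd\sum d_j\langle\lambda,\det V_j\rangle$ by at most half the sum of the positive weights of $\lambda$ on $\Arr(V,V)$.

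We only use the following consequence. Let $w$ be coprime to $d$, and let $V=I\oplus K$ with $0<|I|<d$. Let $\lambda$ have weight $1$ on $I$ and weight $0$ on $K$, and put $a=\dim\Arr(I,K)$. Then the $\lambda$-weights $p$ of the generators satisfy
\begin{equation}
\label{eq:window}
\Bigl|\,p-\frac{w|I|}{d}\Bigr|<\frac a2 .
\end{equation}
The inequality is strict because $a$ is even by~\eqref{eq:RR}, while $w|I|/d$ is not an integer.

\begin{theorem}[{\cite[Theorem 1.2]{PT}}]
If $w$ is coprime to $d$, then $\T(v)_w$ is smooth and proper.
\end{theorem}

For $d=1$ this is clear. The category $\T(v)_w$ contains the weight $w$ skyscraper sheaves at stable points, so it is non-zero. It is preserved by tensor products with perfect complexes on $M$. Determinant line bundles and the duality functor give equivalences
\begin{equation}
\label{eq:period}
\T(v)_w\iso\T(v)_{w+\dv(v)},\qquad \T(v)_w^{\mathrm{op}}\iso\T(v)_{-w}.
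\end{equation}

\subsection{}
\label{subsec:bimod}
Let $\T=\T(v)_w$, with $w$ coprime to $d$. We identify an endofunctor $P$ of $\T$ with the bimodule
\[ (A,B)\longmapsto\RHom(PA,B)^\vee,\qquad A,B\in\T. \]
By Serre duality, this identifies endofunctors with perfect bimodules.

Quasi-coherent complexes on $\cM$ are the ind-objects of perfect complexes. So for $B\in\T$ there is a unique quasi-coherent complex $B^\sharp$ with
\[ \RG(\cM,A\otimes B^\sharp)=\RHom(A,B)^\vee \]
for all perfect $A$. Taking for $A$ vector bundles twisted by powers of an ample line bundle on $M$, one sees that $B^\sharp$ is bounded and that its cohomology sheaves are countably generated. The formula then holds for all $A\in\D(\cM)$, by truncating a locally free resolution of $A$.

A quasi-coherent complex $\cK$ on $\cM\times\cM$ defines the bimodule
\[ (A,B)\longmapsto\RG\bigl(\cM\times\cM,\ \cK\otimes(A\boxtimes B^\sharp)\bigr), \]
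and we call $\cK$ a {\em kernel} for it. Thus $\Delta_*\cO_\cM$ is a kernel for $\id$.

\section{Symmetric powers of the universal sheaf}
\label{sec:sym}

Throughout this section $m\geq n$ is an integer coprime to $d$, and
\[ \T=\T(v)_{-m},\qquad k=m-n+1,\qquad m'=2n-2-m. \]

\subsection{}
\label{subsec:UD}
Define functors from $\T$ to the equivariant derived categories of $X^m$ and $X^{m'}$, for the symmetric groups $\gS_m$ and $\gS_{m'}$, by
\[ U(A)=p_*\bigl(A\otimes\cF^{\boxtimes m}\bigr),\qquad D(A)=p_*\bigl(A\otimes\cL\otimes(\cF^\vee)^{\boxtimes m'}\bigr). \]
Here $p$ is the projection along $\cM$, and $D=0$ if $m'<0$. Put
\[ R=U^*U,\qquad G=D^*D[2k]. \]
By duality on $X^m$ and $X^{m'}$, the K\"unneth formula and~\eqref{eq:det}, these two functors have kernels
\begin{equation}
\label{eq:kernels}
\Sym^m(\cE^\vee)\qquad\text{and}\qquad\Sym^{m'}(\cE)\otimes\det\cE\,[2n-2].
\end{equation}
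We may replace $\Sym^m$ and $\Sym^{m'}$ by the full symmetric algebras. The other summands have the wrong weight for scalar automorphisms, so they define the zero bimodule. The counits of the two adjunctions are given by evaluating polynomials at the identity map of $F$.

Choose $h\in\HH^2(X)$ such that the induced class $h_F\in\Ext^2(F,F)$ has non-zero trace for sheaves $F$ of class $v$. This is possible because the trace is the contraction of $h$ with $v$, and $v\neq0$. The class $h$ induces $h_\cE\in\Ext^2(\cE,\cE)$. By Serre duality the trace of $h_\cE$ is invariant under exchanging the factors. As $H^1(M,\cO_M)=0$, it has the form
\begin{equation}
\label{eq:trace}
c\otimes1+1\otimes c,\qquad c\in H^2(M,\cO_M).
\end{equation}

\subsection{}
\label{subsec:HY}
We now express both kernels~\eqref{eq:kernels} as local cohomology of a single complex. Represent $\cE$ by a complex of vector bundles
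\[ E=\bigl[E^0\xrightarrow{\partial_0}E^1\xrightarrow{\partial_1}E^2\bigr]. \]
Let $W$ be the total space of $E^0\oplus E^{2\vee}$, with points $(\phi,\psi)$, and give the linear functions of $\psi$ cohomological degree $2$. Consider
\[ \cN=\cO_W\otimes\Sym(E^{1\vee}[1])\otimes\det E^2\,[-\rk E^2], \]
whose differential is contraction with $\partial_0\phi$ plus exterior multiplication by $\partial_1^\vee\psi$. It is locally contractible away from the closed set $W_0$ where $\partial_0\phi$ and $\partial_1^\vee\psi$ both vanish. By Serre duality, the points of $W_0$ are the pairs of homomorphisms
\[ \phi:F\to F',\qquad\psi:F'\to F. \]

For a locally closed subset $Y\subset W$ that is stable under scaling $\psi$, define a bimodule over $\T$ by
\[ H_Y(A,B)=\RG\bigl(W,\ \cN\otimes\mathbf R\underline\Gamma_Y(A\boxtimes B^\sharp)\bigr). \]
In this formula $A\boxtimes B^\sharp$ is pulled back to $W$, and its local cohomology along $Y$ is represented by a bounded complex of graded quasi-coherent sheaves on $W$. We then tensor termwise with $\cN$, and form the total complex using direct sums. The bimodule $H_Y$ depends only on $Y\cap W_0$. A closed subset $Y'\subset Y$ gives an exact triangle $H_{Y'}\to H_Y\to H_{Y\setminus Y'}$.

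Each $H_Y$ has an endomorphism $u$ of degree $2$, compatible with these triangles. To define it, write the derivations of $\Sym(E^\vee)$ given by $\mathfrak{gl}(E)$ in terms of multiplications by generators and derivatives with respect to generators. For the generators in $E^{2\vee}$, replace the multiplications by $-\partial/\partial\psi$ and the derivatives by multiplication by $\psi$. In this way the Lie superalgebra $\mathfrak{gl}(E)$ acts on the tensor product of $\cN$ with any module over the fiberwise differential operators on $W$, and the differential of $E$ acts as the differential of $\cN$. The local cohomology above is a complex of such modules. Now choose an affine space bundle over $M\times M$ with affine total space, and let $\Omega$ be the direct image of its relative de Rham complex. This is a bounded, flat, acyclic resolution of $\cO_{M\times M}$ by a commutative dg algebra. We represent $h_\cE$ by a global cocycle in $\mathfrak{gl}(E)\otimes\Omega$, tensor all complexes with $\Omega$, and let $u$ be the action of this cocycle.

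The local cohomology of the total space of a bundle $N$ along its zero section is $\Sym(N)\otimes\det N[-\rk N]$. Hence the local cohomology of $\cN$ along $\{\psi=0\}$ is $\Sym(E^\vee)$, and along $\{\phi=0\}$ it is $\Sym(E)\otimes\det E\,[2n-2]$. Comparing with~\eqref{eq:kernels},
\[ H_{\{\psi=0\}}=R,\qquad H_{\{\phi=0\}}=G. \]
On the first kernel $u$ is the derivation given by $h_\cE$. On the second it is this derivation plus the trace~\eqref{eq:trace}, which comes from the factor $\det E$. The derivations are, up to sign, the actions of $\sum h_i$ on the powers of $X$, where $h_i$ is the class $h$ on the $i$-th factor. So there are Hochschild classes $z_0$ and $z_2$ of degree $2$ on the targets of $U$ and $D$, and a class $z_1=c$ on $\T$, such that
\begin{equation}
\label{eq:u}
u=U^*z_0U\ \text{ on }R,\qquad u=z_1G+Gz_1-D^*z_2D\ \text{ on }G.
\end{equation}

\subsection{}
Let $Z\subset W_0$ be the closed set where $\phi\circ\psi=0$. It contains the loci $\{\phi=0\}$ and $\{\psi=0\}$ of $W_0$. We compute $H_Z$ in two ways, by stratifying according to $\phi$ or according to $\psi$. Let $Z_\phi$ and $Z_\psi$ be the open subsets of $Z$ where $\phi$, respectively $\psi$, is an isomorphism.

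\begin{lemma}
\label{lem:open}
There are maps $q:H_{Z_\phi}\to\id$ and $q':H_{Z_\psi}\to\id[2k]$, whose restrictions to $R$ and to $G$ are the counits, such that
\[ (qu^j)_j:H_{Z_\phi}\to\bigoplus_{j\geq0}\id[2j],\qquad (q'u^j)_j:H_{Z_\psi}\to\bigoplus_{j\geq0}\id[2k+2j] \]
are isomorphisms.
\end{lemma}

The sums are finite in each degree on any pair $(A,B)$, so they are also products.

\begin{proof}
On $Z_\phi$ we have $\psi=0$. The complexes involved are then bounded above, so the tensor products are derived tensor products. Therefore $H_{Z_\phi}$ has as kernel the structure sheaf of the locus of isomorphisms in $\Spec\Sym(\cE^\vee)$, the derived space of homomorphisms $F\to F'$. This locus is $\cM\times_{\mathfrak M}\cM$. Its classical truncation is $\cM$, mapping to $\cM\times\cM$ by the diagonal, which is affine.

By~\ref{subsec:stack}, the cohomology of the structure sheaf of $\cM\times_{\mathfrak M}\cM$ is $\cO_\cM[t]$, where $t$ has degree $-2$ and is given by the trace on $\Ext^2(F,F)$. The derivation $u$ takes $t$ to the trace of $\pm h_F$, a non-zero constant. Let $q$ be the truncation map to $\Delta_*\cO_\cM$. Then $qu^j$ is an isomorphism on the cohomology sheaf of degree $-2j$, which proves the first assertion.

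For the second, replace $E$ by $E^\vee[-2]$, which represents $\RHom(F',F)$. This exchanges $\phi$ and $\psi$. It changes $\cN$ by the line bundle $\det\cE$, and it changes the grading by a constant and by twice the weight of the scalar automorphisms of $F'$. That weight is fixed by $B$, so the change of grading is a shift. It changes $u$ by the class~\eqref{eq:trace}, which acts as zero on cohomology sheaves. So the same argument applies.
\end{proof}

The next lemma is where the weight bound~\eqref{eq:window} is used. It is vacuous when $v$ is primitive.

\begin{lemma}
\label{lem:vanish}
Let $Y\subset Z$ be the locus where $\phi$ is neither zero nor an isomorphism. Then $H_Y=0$. The same holds with $\psi$ in place of $\phi$.
\end{lemma}

\begin{proof}
We first reduce to the local model. The complex $H_Y(A,B)$ is the complex of sections of a quasi-coherent complex on $M\times M$ with countably generated cohomology sheaves. Suppose that the latter is non-zero on a product of two affine open sets, and let $f$ be a function on one of them. A non-zero vector space over $\C(f)$ has uncountable dimension over $\C$, so the cone of $f-\gamma$ is non-zero for some $\gamma\in\C$. Repeating this for generators of the two coordinate rings, we find that the complex remains non-zero after tensoring $A$ and $B$ with perfect complexes on $M$ supported at closed points. So we may assume that $A$ and $B$ are each supported over one point of $M$.

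We can then use~\ref{subsec:local}. Here $B^\sharp$ is the sum of the linear duals of the isotypic components of $B$. The complex $E$ is the sum of~\eqref{eq:localE} and a split acyclic complex. The acyclic summand contributes Koszul complexes on new coordinates and does not change $H_Y$, so we discard it.

Stratify $Y$ by the ranks of the components of $\phi$. For a fixed $\phi$ write
\[ V=K\oplus I,\qquad V'=I\oplus Q, \]
where $K$ is its kernel and $I$ its image. Then $0<|I|<d$ and $|K|=|Q|$. In $\Hom(V,V')\times\Hom(V',V)$, the corresponding stratum of $\{\phi\psi=0\}$ is a vector bundle over the $\GL(V)\times\GL(V')$-orbit of $\phi$, with fiber $\Hom(V',K)$. Its normal space at $(\phi,0)$ is
\[ N=\Hom(K,Q)\oplus\Hom(V',I). \]
The stabilizer of $\phi$ has Levi factor $\GL(K)\times\GL(I)\times\GL(Q)$, and its unipotent radical has Lie algebra $\mathfrak u=\Hom(I,K)\oplus\Hom(Q,I)$.

Filter the local cohomology along the stratum by the order of pole. Invariant cohomology on the orbit is the cohomology of the stabilizer. So, up to shift, the $i$-th graded piece is the Levi-invariant part of a complex with underlying space
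\begin{equation}
\label{eq:piece}
\textstyle\bigwedge^\bullet\mathfrak u^\vee\otimes\bigl(\Sym^iN\otimes\det N\bigr)\otimes\cO\bigl(\Hom(V',K)\bigr)\otimes\det\Hom(V,V')\otimes C.
\end{equation}
Here $C$ is the Koszul complex of $A\otimes B^\sharp$ with respect to the entries of $\xi'\phi-\phi\xi$. Filter~\eqref{eq:piece} by the degree in $\psi$ and the degree in $\mathfrak u^\vee$. This filtration is finite in each cohomological degree, since $A$ and $B^\sharp$ are bounded, and only the differential of $C$ survives on the graded pieces. Let $\lambda$ be the cocharacter of the Levi factor that scales $I$. It suffices to show that all $\lambda$-weights of~\eqref{eq:piece} are positive once $C$ is replaced by its cohomology.

Put
\[ a=\dim\Arr(I,K),\quad b=\dim\Hom(I,K), \]
and define $a'$ and $b'$ in the same way with $Q$ in place of $K$. By~\eqref{eq:RR}, $a-2b=a'-2b'$. The weights of the first four factors of~\eqref{eq:piece} are at least $-b'$, $b'$, $0$ and $b-b'$, respectively.

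To bound the weights of $H^*(C)$, we may replace $A$ and $B$ by terms of their free resolutions over $\Arr(V,V)$ and $\Arr(V',V')$. The entries of $\xi'\phi-\phi\xi$ are of three kinds.
\begin{enumerate}
\item The entries in $\Arr(K,I)$ are the coordinates of negative weight on $\Arr(V,V)$. On a free module, their Koszul complex leaves the functions of the other coordinates. These have weights $\geq0$.
\item The entries in $\Arr(I,Q)$ are the coordinates of positive weight on $\Arr(V',V')$. On the dual of a free module, their Koszul complex leaves the top exterior power, of weight $a'$, tensored with the dual of the functions of the other coordinates. This dual has weights $\geq0$.
\item The remaining entries have weight zero.
\end{enumerate}
Applying~\eqref{eq:window} to the generators of both resolutions, we see that the weights of $H^*(C)$ are greater than $a'-a/2-a'/2$. So the total weight is greater than
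\[ b-b'+\frac{a'-a}{2}=0. \]

Now stratify by $\psi$ instead. Write $V'=K\oplus I$ and $V=I\oplus Q$, where $K$ and $I$ are the kernel and image of $\psi$. Let $a,b$ be the two dimensions attached as above to the decomposition of $V$, and $a',b'$ those attached to $V'$. The fiber of the stratum is now $\Hom(Q,V')$, and
\[ N=\Hom(K,Q)\oplus\Hom(I,V'),\qquad\mathfrak u=\Hom(Q,I)\oplus\Hom(I,K). \]
We filter by the degree in $\phi$. This is again finite in each cohomological degree, because the weight of the scalars in $\GL(V')$ is fixed. The differential of $C$ is now exterior multiplication by $\xi\psi-\psi\xi'$.

The weights of the first four factors are at most $b'$, $-b'$, $0$ and $b-b'$. The entries in $\Arr(I,Q)$ leave a top exterior power of weight $-a$, the entries in $\Arr(K,I)$ leave the zeroth exterior power, and the remaining coordinates contribute weights $\leq0$. By~\eqref{eq:window}, the total weight is less than $b-b'-a+a/2+a'/2=0$. Again there are no invariants.
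\end{proof}

\subsection{}
We can now prove the commutation relation.

\begin{proposition}
\label{prop:relation}
There is an isomorphism
\[ R\iso G\oplus\bigoplus_{j=0}^{k-1}\id[2j]. \]
If $m=n$, one can choose this isomorphism $(\sigma,\delta):G\oplus\id\to R$, and counits of adjunction $\epsilon:R\to\id$ and $\epsilon':G\to\id[2]$, so that
\[ \epsilon\sigma=0,\qquad\epsilon\delta=1,\qquad u\sigma-\sigma u=\delta\epsilon'. \]
\end{proposition}

\begin{proof}
The two lemmas give exact triangles, whose first maps commute with $u$,
\[ G\to H_Z\xrightarrow{(qu^j)}\bigoplus_{j\geq0}\id[2j],\qquad R\to H_Z\xrightarrow{(q'u^j)}\bigoplus_{j\geq0}\id[2k+2j]. \]
The spaces $\Hom^*(\id,G)$ and $\Hom^*(\id,R)$ are finite-dimensional. So in both triangles the second map is bijective on $\Hom^p(\id,-)$ for $p\ll0$.

By the second triangle, for $i\ll0$ there is a unique $e_i\in\Hom^{2i}(\id,H_Z)$ such that, for $j\geq0$, the map $q'u^je_i$ is $1$ if $i+j=-k$ and $0$ otherwise. These satisfy $ue_i=e_{i+1}$. We use this formula to define $e_i$ for all $i$, and the values of $q'u^je_i$ are then as stated for all $i$. Every element of $\Hom^p(\id,H_Z)$ with $p\ll0$ is a combination of the $e_i$ with coefficients in $\HH^*(\T)$.

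Put $b_i=qe_i\in\HH^{2i}(\T)$. The algebra $\HH^*(\T)$ is graded commutative and finite-dimensional, so its elements of non-zero degree generate a nilpotent ideal. By the first triangle, for $j\gg0$ there is an $f\in\Hom^{-2j}(\id,H_Z)$ with $qu^jf=1$. Expanding $f$ in the $e_i$ shows that the $b_i$ generate the unit ideal. Hence $b_0$ is invertible.

The linear equations
\[ \sum_{j\geq0}c_jb_j=1,\qquad\sum_{j\geq0}c_jb_{i+j}=0\quad(i<0) \]
for $c_j\in\HH^{-2j}(\T)$ therefore have a solution with $c_0$ invertible, because their matrix is $b_0$ times the identity modulo the nilpotent ideal. Replace $q$ by $\sum c_jqu^j$. This changes the first triangle by an automorphism of its last term. By~\eqref{eq:u} it changes the counit $q|_R$ by the automorphism $\sum c_jz_0^j$ of $U$, so $q|_R$ is still a counit. We may thus assume that $b_0=1$ and $b_i=0$ for $i<0$.

Both triangles are now split by the $e_i$:
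\[ G\oplus\bigoplus_{i\leq0}\id[-2i]\ \iso\ H_Z\ \iso\ R\oplus\bigoplus_{i\leq-k}\id[-2i]. \]
Taking the cone of $(e_i)_{i\leq-k}$ gives the first assertion.

Now let $k=1$, and let $\pi:H_Z\to R$ be the projection. Put
\[ \sigma=\pi|_G,\qquad\delta=\pi e_0,\qquad\epsilon=q|_R,\qquad\epsilon'=-q'|_G. \]
As $qe_i=0$ for $i<0$, we have $q=\epsilon\pi$. So $\epsilon\sigma=0$ and $\epsilon\delta=1$. The maps $\pi u-u\pi$ and $\delta q'$ both vanish on $R$ and on $e_i$ for $i<-1$, and both take $e_{-1}$ to $\delta$. So they are equal. Restricting them to $G$ gives the last formula.
\end{proof}

\section{Correcting a functor to a fully faithful one}
\label{sec:correct}

This section is purely algebraic, and its notation is independent of the previous ones.

\subsection{}
Let $\cC_0,\cC_1,\cC_2$ be smooth and proper categories whose Serre functors are even shifts, with the same shift for $\cC_0$ and $\cC_1$. The left and right adjoints of a functor between them then agree up to shift. Suppose we are given functors $U:\cC_1\to\cC_0$ and $D:\cC_1\to\cC_2$, and classes $z_i\in\HH^2(\cC_i)$. We denote by $x$ the endomorphisms $z_0-z_1$ of $U$ and $z_1-z_2$ of $D^*$. We denote by $y$ the endomorphisms $z_0-z_1$ of $U^*$ and $z_1-z_2$ of $D$. They are nilpotent and commute with all endomorphisms of these functors. Thus $x$ and $y$ both act on $R=U^*U$ and on $G=D^*D[2]$. Let $\epsilon:R\to\id$ and $\epsilon':G\to\id[2]$ be counits.

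\begin{theorem}
\label{thm:abstract}
Suppose that there is an isomorphism $(\sigma,\delta):G\oplus\id\to R$ such that
\[ \epsilon\sigma=0,\qquad\epsilon\delta=1,\qquad x\sigma-\sigma x=\delta\epsilon'. \]
Then there is a fully faithful functor $\cC_1\to\cC_0$.
\end{theorem}

We shall filter the summands of the powers of $G$ by {\em levels}, and show that each level looks like the cohomology of a Grassmannian. We then correct $U$ one level at a time.

\subsection{}
We begin with some formulas. On both $R$ and $G$, the operator $x-y$ is the difference of the left and right actions of $z_1$. So it commutes with $\sigma$, and it kills all maps to and from $\id$. By induction,
\begin{equation}
\label{eq:power}
x^j\sigma=\sigma x^j+\sum_{i=0}^{j-1}x^i\delta\epsilon'x^{j-1-i},
\end{equation}
and the same holds for $y$.

Since $U^*$ is also right adjoint to $U$, there is a unit $\eta:\id\to R$ of degree $0$, and $\delta=(U^*a)\eta$ for a unique $a\in\End(U)$. Let $\tau$ be the endomorphism of $UD^*$ obtained from $\sigma$ by adjunction, namely
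\[ UD^*\longrightarrow UD^*DD^*\xrightarrow{\ \sigma\ }UU^*UD^*\longrightarrow UD^* \]
(we omit shifts). Write $x_1$ and $x_2$ for the actions of $x$ on the factors $U$ and $D^*$. The commutators of $\sigma$ with $x$ and $y$ become
\[ x_1\tau-\tau x_2=a=\tau x_1-x_2\tau. \]
Put $s=(x_1-x_2)\tau-a$, and let $h_j$ be the complete symmetric polynomial of degree $j$ in $x_1,x_2$. It follows that
\begin{equation}
\label{eq:hecke}
x_1s=sx_2,\qquad x_2s=sx_1,\qquad x_1^j\tau-\tau x_2^j=a\,h_{j-1}.
\end{equation}
If these operators act on a finite-dimensional space on which $a$ is invertible, then $s$ is invertible too. Indeed, its image is a $\C[x_1,x_2]$-submodule which surjects onto the quotient by $(x_1,x_2)$.

\subsection{}
A {\em word} is a composite of the functors $U,U^*,D,D^*$. Let $\cA_i$ be the category of summands of finite sums of shifts of words $\cC_1\to\cC_i$, with morphisms of all degrees. Let $\cV_i$ be the abelian category of {\em modules} over it, meaning graded contravariant linear functors from $\cA_i$ to finite-dimensional graded vector spaces. A summand $P$ of a word acts on modules by
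\[ (PV)(Y)=V(P^*Y). \]
This action is exact, respects adjunctions, and takes $\Hom^*(-,Y)$ to $\Hom^*(-,PY)$. Up to shift, the simple modules $S_Y$ correspond to the indecomposable objects $Y$, and $S_Y$ occurs in $V$ with multiplicity $\dim V(Y)$. We ignore shifts when counting. At this stage modules need not have finite length.

The {\em level} of a simple module $S\in\cV_1$ is the least $l\geq0$ such that $y^l=0$ on $DS$. Levels are bounded, since $y$ is nilpotent. A module in $\cV_1$ has level $\leq l$ if all its simple factors do. A module $V$ in $\cV_0$ or $\cV_2$ has level $\leq l$ if $U^*V$, respectively $D^*V$, does.

\begin{lemma}
\label{lem:simple}
Let $S\in\cV_1$ be simple of level $l$. There are simple modules $S_0\in\cV_0$ and, if $l>0$, $S_2\in\cV_2$, such that modulo modules of level $<l$:
\begin{enumerate}
\item $US$ is an extension of $l+1$ copies of $S_0$, and $U^*S_0$ is an extension of $l+1$ copies of $S$;
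\item $DS$ is an extension of $l$ copies of $S_2$, and $D^*S_2$ is an extension of $l+2$ copies of $S$;
\item on each of these four modules, the order of nilpotency of $x$ or $y$ equals the length, and $a$ is invertible on $US$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Step 1.} Endomorphisms of $S$ of non-zero degree vanish. So for $j\geq1$ we have $\epsilon x^j\delta=0$ on $S$, and~\eqref{eq:power} gives $\epsilon x^j\sigma=\epsilon'x^{j-1}=\epsilon'y^{j-1}$ on $GS$. By adjunction, $x$ has order of nilpotency exactly $l+1$ on $US$. In particular $x^l\eta\neq0$ on $S$.

Write $\eta=\delta\gamma+\sigma\nu$, where $\gamma:\id\to\id$ and $\nu:\id\to G$ have degree $0$. On $S$ we have $x^l\nu=y^l\nu=0$, and $\epsilon'x^j\nu=0$ for degree reasons. So $x^l\sigma\nu=0$ by~\eqref{eq:power}. Hence
\[ x^l\delta=y^l\delta\neq0\ \text{ on }S,\qquad\text{and so}\qquad x^la\neq0\ \text{ on }US. \]

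{\em Step 2.} Let $S=S_Y$, and let $P$ be a word. By adjunction, every non-zero submodule of $PS$ is non-zero on $PY$. Minimizing the dimension of this value shows that every non-zero submodule of $PS$ contains a simple one.

Let $l>0$, and let $V$ be the kernel of $y$ on $DS$. On $D^*V$ we have $\epsilon'x=\epsilon'y=0$. So~\eqref{eq:power} gives
\[ \sigma x^{l+1}=-x^l\delta\epsilon',\qquad x^{l+2}=0\qquad\text{on }D^*V. \]
For any non-zero submodule $V'\subset V$, the map $\epsilon':D^*V'\to S$ is surjective. Therefore $x^{l+1}D^*V'=x^{l+1}D^*V\iso S$. It follows that $V$ has a unique simple submodule $S_2$, that $x^{l+1}D^*S_2\iso S$, and that $x^{l+1}=0$ on $D^*(V/S_2)$. The kernels of the powers of $y$ filter $DS$ with $l$ quotients, each a non-zero submodule of $V$. So $S_2$ occurs exactly $l$ times in $DS$ and is contained in $y^{l-1}DS$. Every other factor $S'$ of $DS$ has $x^{l+1}=0$ on $D^*S'$.

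Next let $V$ be the kernel of $x$ on $US$, and write $1=\delta\epsilon+\sigma\rho$ on $R$. On $U^*V$ we have $\epsilon'y^j\rho=\epsilon y^{j+1}=0$ for $j\geq0$. By~\eqref{eq:power} for $y$, this gives $y^l\sigma\rho=0$, so
\[ y^l=y^l\delta\epsilon,\qquad y^{l+1}=0\qquad\text{on }U^*V. \]
As before, $V$ has a unique simple submodule $S_0$, and $y^lU^*S_0\iso S$. The module $S_0$ occurs exactly $l+1$ times in $US$, and every other factor $S'$ has $y^l=0$ on $U^*S'$. The image of $x^la$ is a non-zero submodule of $V$, so it contains $S_0$. Hence on the multiplicity space of $S_0$ in $US$, the operator $x$ is a single Jordan block and $a$ is invertible.

{\em Step 3.} Let $S'\in\cV_2$ be simple, with $x^p=0$ on $D^*S'$. We claim that $D^*S'$ has level $\leq p-2$, and that its subquotient $\ker x^{p-1}/\im x$ has level $<p-2$.

Let $T$ be any factor of $D^*S'$ of maximal level $l'$, and let $T_0$ be the simple module attached to it by Step 2. For $V\in\cV_1$, let $\mu(V)$ be the multiplicity space of $T_0$ in $UV$. This is an exact functor. By Step 2, $a$ is invertible on $\mu(T')$ for every simple $T'$ of level $\leq l'$. So $a$ is invertible on the finite-dimensional space $\mu(D^*S')$, and therefore so is $s$.

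On this space $x_2^p=0$. By~\eqref{eq:hecke} we get $x_1^p=0$, and then $h_{p-1}=0$. Thus $x_1^{p-1}$ is a multiple of $x_2$ by a polynomial in $x_1,x_2$. It therefore vanishes on $\mu(T)$, which is a Jordan block of size $l'+1$. So $l'\leq p-2$. On the kernel of $x_2^{p-1}$ we have $ah_{p-2}=x_1^{p-1}\tau$, which takes values in the image of $x_2$. Hence $x_1^{p-2}=0$ on $\mu(\ker x^{p-1}/\im x)$. If $l'=p-2$, this shows that $T$ does not occur in that subquotient, and the claim follows.

{\em Step 4.} By Step 3, the factors of $DS$ other than $S_2$ have level $<l$. Modulo level $<l$ we also have $\ker x^{l+1}=\im x$ on $D^*S_2$. So the images of the powers of $x$ filter $D^*S_2$ with $l+2$ quotients, each isomorphic to $x^{l+1}D^*S_2\iso S$. This proves (2).

It follows that $RS=S\oplus GS$ contains $S$ exactly $(l+1)^2$ times, and that its other factors have level $<l$. On the other hand, $US$ contains $S_0$ exactly $l+1$ times, and $U^*S_0$ contains $S$ at least $l+1$ times, because $y^lU^*S_0\iso S$. This forces (1). Statement (3) has been checked along the way.
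\end{proof}

\subsection{}
\label{subsec:ideals}
Define the level of an indecomposable $Y\in\cA_1$ to be that of $S_Y$. Let $\cI_j\subset\cA_1$ consist of the sums of indecomposables of level $\geq j$. The multiplicity of $Y'$ in $GY$ is that of $S_Y$ in $GS_{Y'}$. So by Lemma~\ref{lem:simple}, if $Y$ has level $l$, then $GY$ is the sum of $l(l+2)$ shifts of $Y$ and an object of $\cI_{l+1}$.

In the split Grothendieck ring of $\cA_1$, taken with rational coefficients and with shifts ignored, put
\[ p_j=\prod_{i=0}^{j-1}\bigl([G]-i(i+2)\bigr). \]
By triangularity, the right ideal generated by $p_j$ is the span of $\cI_j$. In particular $p_j=0$ for $j\gg0$. Since $\cA_1$ is generated by the powers of $G$, each $\cA_i$ has finitely many indecomposables up to shift, and all modules have finite length. We also see that $\cI_j$ is closed under composition with $\cA_1$ on both sides. It is closed under adjoints, because $Y^*$ is a summand of $Y^*YY^*$.

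Let $\cI_j^0\subset\cA_0$ consist of the summands of the objects $UY$ with $Y\in\cI_j$. Let $\cV_i^l$ be the quotient of the category of modules of level $\leq l$ by those of level $<l$. Then $\cV_1^l$ is the category of modules over $\cI_l$ that vanish on $\cI_{l+1}$, and $\cV_0^l$ is described in the same way by $\cI_l^0$ and $\cI_{l+1}^0$.

\begin{proposition}
\label{prop:model}
Let $S\in\cV_1$ be simple of level $l\geq1$, and put $N=2l+1$. After forgetting the gradings, there are full subcategories of $\cV_0^l,\cV_1^l,\cV_2^l$ which contain $S_0,S,S_2$, are closed under subquotients, and are preserved by all words, with the following description. They are the module categories of
\[ H^*(\Gr(l+1,N)),\qquad H^*(\Gr(l,N)),\qquad H^*(\Gr(l-1,N)), \]
and the bimodules giving $U$ and $D^*$ are the cohomology rings of the two-step flag varieties.
\end{proposition}

\begin{proof}
Let $\Lambda_0,\Lambda_1,\Lambda_2$ be the local algebras whose module categories are the Serre subcategories generated by $S_0,S,S_2$. By Lemma~\ref{lem:simple}, the bimodule of $U$ has an element $e$ such that $e,xe,\dots,x^le$ is a basis both over $\Lambda_0$ and over $\Lambda_1$. Since $e$ generates on both sides, its annihilators in $\Lambda_0[x]$ and $\Lambda_1[x]$ are two-sided ideals. They are generated by monic polynomials, whose coefficients must then be central. The same applies to $D^*$. So the two bimodules are algebras
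\[ \Gamma=\Lambda_0[x_1]/(P_0)=\Lambda_1[x_1]/(Q_1),\qquad\Gamma'=\Lambda_1[x_2]/(P_1)=\Lambda_2[x_2]/(Q_2), \]
where $P_0,Q_1,P_1,Q_2$ are monic of degrees $l+1$, $l+1$, $l$, $l+2$. We are free to divide the $\Lambda_i$ by proper ideals that generate the same ideals in $\Gamma$ and in $\Gamma'$. The commutator ideals have this property, so we may assume that the $\Lambda_i$ are commutative.

The bimodule of $UD^*$ is $\Sigma=\Gamma\otimes_{\Lambda_1}\Gamma'$. As $a$ is invertible on it, so is $s$. Conjugation by $s$ is an automorphism $\iota$ of the algebra $\Sigma$ which fixes $\Lambda_0$ and $\Lambda_2$ and exchanges $x_1$ and $x_2$. So $x_1$ and $x_2$ are both roots of $P_0$ and of $Q_2$. By~\eqref{eq:hecke}, the divided differences of $P_0$ and $Q_2$ at $(x_1,x_2)$ vanish. Comparing degrees, we get
\[ P_0(t)=(t-x_1)P_1(t),\qquad Q_2(t)=(t-x_2)Q_1(t). \]

Let $\tilde\Lambda$ be obtained from $\Lambda_1$ by universally adjoining the ordered roots $t_1,\dots,t_l$ of $P_1$ and $t_{l+1},\dots,t_N$ of $Q_1$. It contains $\Sigma$, with $x_2=t_l$ and $x_1=t_{l+1}$. It is obtained from $\Sigma$ by splitting the quotients of $P_0$ and $Q_2$ by $(t-x_1)(t-x_2)$, which are $\iota$-invariant. So $\iota$ extends to an automorphism $s_l$ of $\tilde\Lambda$ that exchanges $t_l$ and $t_{l+1}$ and fixes the other $t_i$. For $i\neq l$, let $s_i$ be the $\Lambda_1$-automorphism that exchanges $t_i$ and $t_{i+1}$. Put
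\[ W_0=\gS_{l+1}\times\gS_l,\qquad W_1=\gS_l\times\gS_{l+1},\qquad W_2=\gS_{l-1}\times\gS_{l+2}. \]
The $s_i$ corresponding to generators of $W_j$ fix $\Lambda_j$. Writing $\C[\mathbf t]=\C[t_1,\dots,t_N]$, we claim that
\[ \tilde\Lambda=\Lambda_j\otimes_{\C[\mathbf t]^{W_j}}\C[\mathbf t]\qquad(j=0,1,2). \]
For $j=1$ this is the definition. For $j=0$, note that $\Lambda_0[t_1,\dots,t_{l+1}]$ is the splitting algebra of $P_0$ over $\Lambda_0$. The coefficients of $\prod_{i>l+1}(t-t_i)=Q_1(t)/(t-x_1)$ lie in this algebra and are fixed by $s_1,\dots,s_l$. So they lie in $\Lambda_0$, which proves the claim. The case $j=2$ is symmetric.

Hence there are Demazure operators $\partial_i$ on $\tilde\Lambda$, characterized by $f-s_if=(t_i-t_{i+1})\partial_if$ and $s_i\partial_i=\partial_i$. Any two simple reflections of $\gS_N$ lie in a common $W_j$, so the $\partial_i$ satisfy all the relations of the nil-Hecke algebra. That algebra is the algebra of endomorphisms of $\C[\mathbf t]$ over $\C[\mathbf t]^{\gS_N}$. By Morita theory,
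\[ \tilde\Lambda=\Lambda\otimes_{\C[\mathbf t]^{\gS_N}}\C[\mathbf t],\qquad\Lambda=\tilde\Lambda^{\gS_N}. \]
The algebras $\Lambda_j$, $\Gamma$ and $\Gamma'$ are the invariants of parabolic subgroups. Dividing them by the maximal ideal of $\Lambda$ gives the stated cohomology rings.
\end{proof}

\subsection{}
\label{subsec:model}
We call the triple of Proposition~\ref{prop:model} a {\em model of level $l$}, and we write $\bar P$ for the bimodule by which a functor $P$ acts on it. The model consists of the weight spaces $1$, $-1$, $-3$ of the minimal categorification~\cite{CR} of the $\mathfrak{sl}_2$-module of highest weight $2l+1$. The functors $U$ and $D^*$ act by its raising functor $\sE$, and their adjoints by its lowering functor $\sF$. Let $\bar\cI_j$ and $\bar\cI_j^0$ consist of the summands of the images of $\cI_j$ and $\cI_j^0$. We need three facts, for $1\leq j\leq l$.

\smallskip
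(a) {\em The bimodule $\sE^{(j)}\sF^{(j)}$ lies in $\bar\cI_j$, and every object of $\bar\cI_j$ is a summand of a bimodule of the form $\sE^jY$.} Indeed, by the $\mathfrak{sl}_2$ relations the image of $p_j$ is $j!^2\,[\sE^{(j)}\sF^{(j)}]$. Both statements then follow from~\ref{subsec:ideals} and the Krull--Schmidt theorem.

\smallskip
(b) {\em The identity bimodule does not lie in $\bar\cI_1$.} Otherwise the counit $\sE\sF\to\id$ would split. But every map $\id\to\sE\sF$ is the unit followed by multiplication by a cohomology class of the flag variety. Its composite with the counit has positive degree, because $\dim\Gr(l,N)>\dim\Gr(l-1,N)$.

In particular the functor $\id$ of $\cC_1$ has no indecomposable summand $Y$ in $\cI_1$, since $Y$ would act as the identity on the model attached to $S_Y$.

\smallskip
(c) Put $A_j=\sE^{(j+1)}\sF^{(j)}$ and $L_0=A_0=\bar U$. By (a), $A_j\in\bar\cI_j^0$. {\em There are exact sequences of bimodules
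\[ 0\to L_j\to A_j\to L_{j-1}\to0 \]
such that $L_l$ is invertible, and such that the $j$-th sequence splits after composition on the right with any object of $\bar\cI_j$.}

These sequences come from the Rickard complex $A_l\to\dots\to A_0$. Its homology is concentrated at $A_l$ and is invertible (\cite[Theorem 6.6]{CR}; see also~\cite[Section 5]{Ver}). Moreover, Vera~\cite{Ver} proves that the Rickard complexes $\Theta$ satisfy $\Theta\sE\simeq\sF\Theta$ up to homotopy and a shift by one; his complexes are dual to ours. By iteration, $A_\bullet\sE^j$ is homotopy equivalent to a complex in homological degrees $\geq j$. Together with (a), this gives the splitting.

\subsection{}
\label{subsec:syz}
For $j\geq1$, write $P\approx_jP'$ if $P$ and $P'$ become isomorphic after adding objects of $\cI_j$ or $\cI_j^0$. We use the same notation in a model, with $\bar\cI_j$ and $\bar\cI_j^0$. We shall use Schanuel's lemma in the following form. If two maps $J\to P$ and $J'\to P$ factor through each other, then their fibers $K$ and $K'$ satisfy $K\oplus J'\iso K'\oplus J$.

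Since $\cI_j$ has finitely many indecomposables up to shift, there is a map $B_j\to\id$ with $B_j\in\cI_j$ through which every map from $\cI_j$ to $\id$ factors. Let $\Omega_j$ be its fiber. For $Y\in\cI_j$, the counits $YY^*\to\id$ and $Y^*Y\to\id$ factor through $B_j$. Hence $B_jY\to Y$ and $YB_j\to Y$ are split surjections. It follows that composition with $\Omega_j$ or $\Omega_j^*$, on either side, preserves $\cI_i$ for all $i\geq j$. Moreover
\begin{equation}
\label{eq:omega}
\Omega_j^*\Omega_j\approx_j\id\approx_j\Omega_j\Omega_j^*.
\end{equation}
To see the first relation, consider the triangles
\[ \id\to B_j^*\to\Omega_j^*,\qquad\Omega_j^*\Omega_j\to\Omega_j^*B_j\to\Omega_j^*. \]
Any map from $Y\in\cI_j$ to $\Omega_j^*$ lifts to $B_j^*$, because $Y^*\to Y^*B_j^*$ is a split injection. It lifts to $\Omega_j^*B_j$, because $YB_j\to Y$ splits. So Schanuel's lemma applies. The second relation is symmetric.

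Let $j\leq l$. By~\ref{subsec:ideals}, $\Omega_j$ and $\Omega_j^*$ act on $\cV_1^l$. They act as the kernel of $B_j\to\id$ and the cokernel of $\id\to B_j^*$, so they preserve every model of level $l$. In such a model the surjections $A_j\to L_{j-1}$ and $L_{j-1}\bar B_j\to L_{j-1}$ factor through each other. Indeed, $A_j\bar B_j\to A_j$ splits, and $A_j\bar B_j\to L_{j-1}\bar B_j$ splits by (c). Thus
\[ L_j\oplus L_{j-1}\bar B_j\iso L_{j-1}\bar\Omega_j\oplus A_j. \]
By induction on $j$, we have $L_j\bar\cI_i\subset\bar\cI_i^0$ and $L_j^*\bar\cI_i^0\subset\bar\cI_i$ for $i\geq j$, and
\begin{equation}
\label{eq:L1}
L_j\approx_jL_{j-1}\bar\Omega_j.
\end{equation}
With~\eqref{eq:omega} this gives $L_{j-1}^*L_{j-1}\approx_j\bar\Omega_jL_j^*L_j\bar\Omega_j^*$. Since $L_l$ is invertible, descending induction yields
\begin{equation}
\label{eq:L2}
L_j^*L_j\approx_{j+1}\id\qquad(0\leq j<l).
\end{equation}

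\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Put $\Phi_0=U$. For $j\geq1$, let $\Phi_j$ be obtained from $\Phi_{j-1}\Omega_j$ by discarding all indecomposable summands that lie in $\cI_j^0$. Then $\Phi_j\cI_i\subset\cI_i^0$ and $\Phi_j^*\cI_i^0\subset\cI_i$ for $i\geq j$, and $\Phi_j$ acts on the models of level $\geq j$. We prove by induction on $j$ that
\begin{enumerate}
\item $\Phi_j^*\Phi_j\iso\id\oplus Z_j$, with $Z_j\in\cI_{j+1}$;
\item $\bar\Phi_j\approx_{j+1}L_j$ in every model of level $>j$.
\end{enumerate}
For $j=0$ both statements hold, with $Z_0=G$.

Assume them for $j-1$, and write $\Phi=\Phi_j$. By~\eqref{eq:omega} we have $\Phi^*\Phi\approx_j\id$. By (b), this means that $\Phi^*\Phi\iso\id\oplus Z$ with $Z\in\cI_j$, and $Z^*\iso Z$ by the Krull--Schmidt theorem. By~\eqref{eq:L1},
\begin{equation}
\label{eq:PhiL}
\bar\Phi\approx_jL_j\quad\text{in every model of level }\geq j.
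\end{equation}

Suppose that $Z\notin\cI_{j+1}$. The quotient of the module $\Hom^*(-,\id)$ by the maps factoring through $\cI_{j+1}$ has level $\leq j$, and $Z$ does not kill it. Among its quotients not killed by $Z$ choose one, $V$, of minimal length, and let $S\subset V$ be simple. Then $ZS=ZV\neq0$. As $Z$ kills all modules of level $<j$, the level of $S$ is $j$.

We claim that the evaluation map
\begin{equation}
\label{eq:eval}
\Hom^*(\id,Z)\longrightarrow\Hom^*(S,ZS)
\end{equation}
is surjective. By adjunction, any map $S\to ZS$ extends to a map $V\to ZV$. By projectivity this lifts to a map $\Hom^*(-,\id)\to\Hom^*(-,Z)$, that is, to a map $\id\to Z$. By naturality the latter induces the given map on $S$, which proves the claim. The functor $\Hom^*(-,ZS)=\Hom^*(Z-,S)$ inverts maps with kernel and cokernel of level $<j$. So $ZS$ is non-zero in $\cV_1^j$, and the target of~\eqref{eq:eval} may be computed there.

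Consider the model attached to $S$. In it $L_j$ is invertible, so it is indecomposable, and by (b) it does not lie in $\bar\cI_j^0$. By~\eqref{eq:PhiL}, $\bar\Phi\iso L_j\oplus P$ for some $P$, and $P\neq0$ because $ZS\neq0$. So $\Phi S$ is decomposable, also as a graded module, and it has two non-zero orthogonal idempotents of degree $0$. Now compare
\[ \End^*(\Phi)=\Hom^*(\id,\id\oplus Z),\qquad\End^*(\Phi S)=\C\oplus\Hom^*(S,ZS). \]
By the claim, the image of $\Hom^*(\id,Z)$ in $\End^*(\Phi S)$ has codimension one. It therefore contains a non-zero linear combination of the two idempotents. So $\Phi$ has a non-nilpotent endomorphism of degree $0$ that factors through $\Phi Z\in\cI_j^0$. By Fitting's lemma $\Phi$ has a non-zero summand in $\cI_j^0$, contrary to its definition. This proves (1).

For (2), work in a model of level $>j$, and let $P$ be either $\bar\Phi$ or $L_j$. By (1) and~\eqref{eq:L2}, $P^*P\approx_{j+1}\id$. If $Y\in\bar\cI_j^0$ is a summand of $P$, then $Y^*Y\in\bar\cI_j$ is a summand of $P^*P$, so it lies in $\bar\cI_{j+1}$ by (b). As $Y$ is a summand of $YY^*Y$, it lies in $\bar\cI_{j+1}^0$. So~\eqref{eq:PhiL} improves to (2), and the induction is complete.

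For $j\gg0$ we have $\cI_{j+1}=0$, so $\Phi_j^*\Phi_j\iso\id$. A comonad that is isomorphic to the identity functor has invertible counit. Hence $\Phi_j$ is fully faithful.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

\subsection{}
We prove Theorem~\ref{thm:main2} first, since it is needed in order to apply Theorem~\ref{thm:abstract}.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
By~\eqref{eq:period} we may assume that $w=-m$ with $m\geq2n-1$. Then $D=0$, and Proposition~\ref{prop:relation} gives $U^*U\iso\bigoplus_{j=0}^{m-n}\id[2j]$. Let $\mathbf S$ be the Serre functor of $\T(v)_w$. The Serre functor of the target of $U$ is $[2m]$, so the right adjoint of $U^*U$ is $\mathbf SU^*U[-2m]$. Therefore
\[ \bigoplus_{j=0}^{m-n}\id[-2j]\iso\bigoplus_{j=0}^{m-n}\mathbf S[-2n-2j]. \]
The split Grothendieck group of endofunctors is a free module over $\Z[q^{\pm1}]$, where $q$ acts by the shift. Cancelling $\sum q^{-2j}$ gives $\mathbf S\iso[2n]$.
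\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
The category $\D(X^{[n]})$ is equivalent to its opposite, so by~\eqref{eq:period} we may assume that $w=-n$. Take $m=n$ in Section~\ref{sec:sym}. Let $\cC_1=\T(v)_{-n}$, and let $\cC_0$ and $\cC_2$ be the targets of $U$ and $D$, with $\cC_2=0$ if $n=1$. The Serre functors of $\cC_0$ and $\cC_2$ are $[2n]$ and $[2n-4]$. That of $\cC_1$ is $[2n]$, by Theorem~\ref{thm:main2}.

By~\eqref{eq:u}, on both $R$ and $G$ the operator $x$ of Section~\ref{sec:correct} is $u$ minus the right action of $z_1$. That action commutes with $\sigma$. So Proposition~\ref{prop:relation} provides the hypotheses of Theorem~\ref{thm:abstract}, and we obtain a fully faithful functor $\T(v)_{-n}\to\cC_0$.

By Bridgeland--King--Reid~\cite{BKR} and Haiman~\cite{Hai}, $\cC_0\iso\D(X^{[n]})$. The image of our functor is a non-zero admissible subcategory. Since $X^{[n]}$ is connected and has trivial canonical bundle, such a subcategory is the whole derived category~\cite{Bri}.
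\end{proof}

\subsection{}
We end with two cases that we do not treat. If $v$ is isotropic and not primitive, the reduced moduli stack is not classical, and the global construction of~\ref{subsec:HY} would have to be carried out on a derived stack.

The second case is that of the weights coprime to $d$ but not congruent to $\pm n$. Some restriction on the weight in Theorem~\ref{thm:main1} is necessary. Already for primitive Mukai vectors, there are moduli spaces of the same dimension on the same K3 surface that are not derived equivalent~\cite{MM}. One may still hope that every $\T(v)_w$ with $w$ coprime to $d$ is the twisted derived category of some variety of K3$^{[n]}$-type. Proposition~\ref{prop:relation} holds in all these weights, but it places $\T(v)_{-m}$ in weight $-k$ of the would-be $\mathfrak{sl}_2$-action and $\D(X^{[m]})$ in weight $2-k$. These weights are opposite only when $k=1$. For $k>1$ our method would need a geometric description of the weight space $k$.

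\end{document}
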